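\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\defn}[1]{{\bfseries #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\varnothing}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Small}{\textsc{Small}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Va}{V_{\mathrm a}}
\newcommand{\Vb}{V_{\mathrm b}}
\newcommand{\Vc}{V_{\mathrm c}}
\newcommand{\Vr}{V_{\mathrm{root}}}

\title{Bounded degree spanning trees\\ from the connectivity threshold onwards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

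\begin{abstract}
We give an asymptotically sharp criterion for a bounded degree spanning tree to be contained in a random graph, valid from the moment the graph becomes connected. It implies the conjecture of Glebov, Johannsen and Krivelevich that, with high probability, all such trees are present as soon as a Hamilton path is.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \defn{binomial random graph} $G(n,p)$ keeps each edge of $K_n$ independently with probability $p$, and the \defn{random graph process} adds the edges of $K_n$ to the empty graph one by one, in a uniformly random order.
Erd\H{o}s and R\'enyi~\cite{ER59} showed that $G(n,p)$ is connected with high probability (\whp{}) exactly when $np-\log n\to\infty$.\footnote{Logarithms are natural unless a base is shown.}
The process \whp{} becomes connected when it loses its last isolated vertex~\cite{BT85}.

Alon, Krivelevich and Michaeli~\cite{AKM} exhibited a specific connected spanning graph which $G(n,p)$ contains \whp{} whenever $np-\log n\to\infty$.
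Their graph, the \defn{KeyChain}, is a cycle with $\lfloor\log n\rfloor$ pendant edges, attached at equal intervals of length $(2+o(1))\rho$, where
\[
  \rho:=\frac{\log n}{\log\log n}.
\]
They left open which spanning trees appear in this range, and whether a hitting time version holds.
We address both questions for the family $\cT(n,\Delta)$ of $n$-vertex trees with maximum degree at most a constant $\Delta$.

There is a simple obstruction.
Vertices of degree $1$ must be leaves of every spanning tree, and in a random graph they lie far apart: joining $j$ of them takes about $(j-1)\rho$ edges.
Accordingly, call a set $K$ of vertices of a graph \defn{$r$-scattered} if, for every $j$, each subtree that contains $j$ vertices of $K$ has at least $(j-1)r$ edges.
Let $\kappa_r(T)$ be the largest size of an $r$-scattered set of leaves of a tree $T$, and let $n_1(G)$ be the number of vertices of degree $1$ in $G$.
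Our main result says that this obstruction is essentially the only one.

\begin{theorem}\label{thm:main}
Fix $\Delta$ and $0<\eps<1$.
Then \whp{} the following holds simultaneously for every graph $G$ of the random graph process that has no isolated vertices, and every $T\in\cT(n,\Delta)$.
\begin{description}
\item[(i)] If $n_1(G)\le\kappa_{(1+\eps)\rho}(T)$, then $G$ contains $T$.
\item[(ii)] If $n_1(G)>\kappa_{(1-\eps)\rho}(T)$, then $G$ does not contain $T$.
\end{description}
In particular, {\bf (i)} and {\bf (ii)} hold \whp{} for $G\sim G(n,p)$ whenever $np-\log n\to\infty$.
\end{theorem}

Every $T\in\cT(n,\Delta)$ has two leaves at distance $\Omega(\log n)$, so $\kappa_{3\rho/2}(T)\ge2$.
A graph with a Hamilton path has no isolated vertices and at most two vertices of degree $1$.
Theorem~\ref{thm:main} therefore gives the following statement, conjectured by Glebov, Johannsen and Krivelevich (see~\cite{Gle13} and~\cite[Section~1]{Mon19}).

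\begin{theorem}\label{thm:gjk}
For every fixed $\Delta$, \whp{} the first graph of the random graph process that contains a Hamilton path contains every tree in $\cT(n,\Delta)$.
\end{theorem}

The proof also covers the KeyChain.
We show that \whp{} it appears at the first moment at which there are no isolated vertices and $n_1\le\lfloor\log n\rfloor$, which implies the main theorem of~\cite{AKM}.

\subsection{Discussion}

\paragraph{Hamiltonicity}
The process \whp{} becomes Hamiltonian when its minimum degree reaches $2$~\cite{AKS85,Bol84}, and Theorem~\ref{thm:gjk} is an analogue of this for trees.
If $np-\log n-\log\log n\to c$, then \whp{} $G(n,p)$ has no isolated vertices, and $n_1$ is asymptotically Poisson with mean $x=e^{-c}$.
Hence the probability that $G(n,p)$ contains all of $\cT(n,\Delta)$ tends to $e^{-x}(1+x+x^2/2)$, for every fixed $\Delta\ge2$.

\paragraph{Spanning trees in random graphs}
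Montgomery~\cite{Mon19} proved Kahn's conjecture in a strong form: $G(n,C\log n/n)$ \whp{} contains all of $\cT(n,\Delta)$, for some $C=C(\Delta)$.
Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} recently showed that a large absolute constant $C$ suffices.
The value $C=1+o(1)$ was obtained for trees with linearly many leaves or a bare path of linear length by Hefetz, Krivelevich and Szab\'o~\cite{HKS12}, and for combs and some other trees by Montgomery~\cite{Mon14}.
Glebov, Johannsen and Krivelevich~\cite{Gle13} proved their conjecture for the two classes of~\cite{HKS12}.
Very recently, Chen and Zhang~\cite{CZ} proved that a regular graph contains all of $\cT(n,\Delta)$ if its degree exceeds the absolute values of its nontrivial eigenvalues by a factor of $C\Delta^4$.
That theorem applies to any graph with such a spanning subgraph, but the graphs that matter here have minimum degree $1$ or $2$.

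\paragraph{The number of leaves}
Theorem~\ref{thm:main} determines how many leaves guarantee that a tree is present at the moment of connectivity.

\begin{proposition}\label{prop:leaves}
Fix $\Delta\ge3$ and $0<\eps<1$.
Then \whp{} the first connected graph of the process contains every tree in $\cT(n,\Delta)$ with at least $(\Delta-1)^{(1+\eps)\rho}$ leaves, but not every tree in $\cT(n,\Delta)$ with at least $(\Delta-1)^{(1-\eps)\rho}$ leaves.
\end{proposition}

Both quantities are $n^{o(1)}$.
We note that Theorem~\ref{thm:main} does not decide the case in which $n_1(G)$ lies between the two values of $\kappa$, and that we do not treat trees of growing degree.

\subsection{Proof outline}

We grow the tree by the extendability method of~\cite{Gle13,Mon19}, which builds on~\cite{FP87,Hax01}, and finish by absorption.
As in~\cite{Kri10}, we finish either with leaves or with bare paths.
The method leaves order $n\log\log n/\log n$ vertices uncovered.
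At our density a tree can have too few leaves to absorb them, while its bare paths are too short to do so.
Two ingredients close this gap.

The first is an unusually dense small subgraph, which we find by selecting vertices with atypically many neighbours among those selected before.
By passing the uncovered vertices through this subgraph, we confine them to a prescribed set of size $o(n/\log n)$.
Confining the leftover to a prescribed set is an idea from~\cite{Mon19}, and the use of a sequence of shrinking sets comes from iterative absorption (see~\cite{BGKLMO}).

The second is an absorber for this set made of paths of length $O(\log n)$ with fixed ends.
The paths pick up the leftover vertices by means of Montgomery's robustly matchable graphs~\cite{Mon19}, and this permutes them.
A routing network restores their order, in the spirit of the sorting networks of~\cite{HMMP} and the linking systems of~\cite{CLZ}.
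Our network has a leftover of its own, but it is at most half as large as the set we started with, so we can recurse.

The vertices of degree $1$ are handled separately, by Janson's inequality.

\paragraph{Organisation of the paper}
Section~\ref{sec:prem} collects the tools.
Section~\ref{sec:random} establishes the properties of random graphs that we need, including the two ingredients above.
Section~\ref{sec:embed} deduces Theorem~\ref{thm:main} from these properties deterministically, and Section~\ref{sec:leaves} proves Proposition~\ref{prop:leaves}.

\section{Preliminaries}\label{sec:prem}

Throughout, $\Delta\ge3$ and $0<\eps<1$ are fixed and $n$ is large.
Implicit constants may depend on $\Delta$ and $\eps$, and we omit immaterial rounding.
Put
\[
  \lambda=\lceil\log n\rceil,\qquad d_0=4\Delta^{300}.
\]

\subsection{Notation}

We write $|H|$ for the number of vertices of a graph $H$, and $\Gamma_H(U)$ for the set of vertices that have a neighbour in $U$; this set may meet $U$.
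The sets of vertices of degree $1$ and of degree at most $1$ are $D_1(H)$ and $D_{\le1}(H)$.
A path is \defn{bare} if all its vertices have degree $2$ in the ambient graph.
A graph is \defn{$m$-joined} if it has an edge between any two disjoint sets of at least $m$ vertices.
A set $A$ \defn{$(d,m)$-expands into} a set $W$ if $|\Gamma(U)\cap W|\ge d|U|$ for all $U\subseteq A$ with $|U|\le2m$.

\subsection{Probabilistic bounds}

We use the Chernoff bounds and the following inequality; see~\cite[Chapter~2]{JLR} for both.

\begin{theorem}[Janson's inequality]\label{thm:janson}
Let $(E_\phi)$ be a finite family of nonempty sets of edges of $K_N$.
Let $\mu=\sum_\phi q^{|E_\phi|}$, and let $\Sigma$ be the sum of $q^{|E_\phi\cup E_\psi|}$ over the ordered pairs $(\phi,\psi)$ with $E_\phi\cap E_\psi\ne\es$, including those with $\phi=\psi$.
The probability that $G(N,q)$ contains no $E_\phi$ is at most $\exp(-\mu^2/(2\Sigma))$.
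\end{theorem}

\begin{claim}\label{cl:basic}
\leavevmode
\begin{description}
\item[(a)] If $m\to\infty$ and $mq\ge3\log(eN/m)$, then $G(N,q)$ is \whp{} $m$-joined.
\item[(b)] A binomial random bipartite graph with sides of size $a$ and edge probability at least $3\log a/a$ has a perfect matching with probability $1-O(1/a)$.
\end{description}
\end{claim}

Part {\bf (a)} follows from the union bound $\binom Nm^2e^{-qm^2}$.
For {\bf (b)} see~\cite[Section~4.1]{JLR}.

\subsection{Extendability and corollaries}

A subgraph $S\subseteq H$ of maximum degree at most $d$ is \defn{$(d,m)$-extendable} if
\[
 |\Gamma_H(U)\sm V(S)|\ge(d-1)|U|-\sum_{u\in U\cap V(S)}(\deg_S(u)-1)
\]
for all $U\subseteq V(H)$ with $|U|\le2m$.
For subgraphs of maximum degree at most $d/2$, the definition directly gives the following.
\begin{description}
\item[(E1)] If $V(H)$ $(d,m)$-expands into $V(H)\sm V(S)$, then $S$ is $(d,m)$-extendable.
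If $S$ is $(d,m)$-extendable, then $V(H)$ $(d/2,m)$-expands into $V(H)\sm V(S)$.
\item[(E2)] Extendability is preserved by adding an edge of $H$ between two vertices of $S$.
It is also preserved by deleting a leaf, since the leaf becomes an unused neighbour of the vertex whose degree drops.
\end{description}
Repeated application of~\cite[Corollaries~3.7 and~3.12]{Mon19} gives the next lemma.
The second corollary allows paths of any length at least $2\lceil\log(2m)/\log(d-1)\rceil+1$, which is at most $\lambda$ here.

\begin{lemma}[\cite{Mon19}]\label{lem:ext}
Let $d\ge100$, let $H$ be $m$-joined with $|H|\le n$, and let $S\subseteq H$ be $(d,m)$-extendable.
Let $F$ be a graph obtained from $S$ by a sequence of operations, each of which attaches a new leaf, or joins two distinct vertices by a path of length at least $\lambda$ with new interior vertices.
If $F$ has maximum degree at most $d/2$ and $|F|\le|H|-10dm$, then the identity on $S$ extends to an embedding of $F$ in $H$ with $(d,m)$-extendable image.
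\end{lemma}

The following cleaning argument is standard.

\begin{lemma}\label{lem:clean}
Let $d\ge1$, let $H$ be $m$-joined and let $W\subseteq V(H)$ have size at least $10dm$.
There is a set $B$ with $|B|<m$ such that $V(H)\sm B$ $(d,m)$-expands into $W\sm B$.
\end{lemma}

\begin{proof}
Take a largest set $B$ with $|B|\le3m$ and $|\Gamma(B)\cap(W\sm B)|\le d|B|$.
If $|B|\ge m$, joinedness gives $|\Gamma(B)\cap(W\sm B)|\ge|W|-4m>3dm$, which is impossible.
So $|B|<m$.
If a set $U$ violated the conclusion, then $B\cup U$ would contradict the choice of $B$.
\end{proof}

We will also need to cover prescribed vertices.
The next lemma is a variant of the covering lemmas of~\cite{Gle13,Mon19}, and uses their rollback idea.

\begin{lemma}\label{lem:cover}
There is $C_1=C_1(\Delta)\ge1$ for which the following holds.
Let $d\ge d_0$, let $H$ be $m$-joined with $|H|\le n$, let $S\subseteq H$ be $(d,m)$-extendable, and let $X$ be a set of isolated vertices of $S$.
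Let $F$ be obtained from $S-X$ by repeatedly attaching leaves, with maximum degree at most $\Delta$ and $|F|+|X|\le|H|-12dm$.
Let $Q$ be a set of at least
\[
  C_1\left(|X|+|X|^{0.99}m^{0.01}\right)
\]
vertices of $F$, all at distance at least $\frac12\log_\Delta n$ from $S-X$.
Then the identity on $S-X$ extends to an embedding $\phi$ of $F$ in $H$ with $(d,m)$-extendable image and $X\subseteq\phi(Q)$.
\end{lemma}

\begin{proof}
Put $b=\Delta^{300}$ and $\bar k=\lceil\log_bm\rceil$, so that $2\bar k+1\le\frac12\log_\Delta n$.
Let $a_{-1}=|X|$, and for $0\le k\le\bar k$ let
\[
  a_k=\min\{|X|,\lceil m/b^k\rceil\}=O\left(|X|^{0.99}m^{0.01}\Delta^{-3k}\right).
\]
The new vertices of $F$ form trees rooted in $S-X$, and we measure depth from the roots.

For $k=\bar k,\dots,0$ in turn, do the following $a_{k-1}+\Delta a_k$ times.
Choose a deepest remaining vertex $v$ of $Q$, let $u$ be its ancestor at distance $2k+1$, and remove the child of $u$ towards $v$ with all its remaining descendants.
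We call the removed part a branch of type $k$ with top $u$.
Since $v$ was deepest, the branch contains at most $\Delta^{2k+1}$ vertices of $Q$.
For a suitable $C_1$ we have $\sum_k(a_{k-1}+\Delta a_k)\Delta^{2k+1}\le|Q|$, so the procedure can be completed.

Embed what is left of $F$ by Lemma~\ref{lem:ext}, starting from $S$.
We then restore the branches in reverse order, maintaining an extendable graph $S^*\supseteq S$ which only grows by attaching leaves.
Consider a branch of type $k$, with $u,v$ as above.
It \emph{succeeds} if we can attach to $S^*$ two disjoint pendant paths of length $k$, one at $\phi(u)$ and one at an uncovered vertex $x\in X$, so that the result is extendable and the tips of the paths are adjacent in $H$.
In that case we attach them and map the $u$--$v$ path onto the resulting $\phi(u)$--$x$ path, \emph{without} adding its middle edge to $S^*$.
The rest of the branch, or all of it in case of failure, is embedded by Lemma~\ref{lem:ext}.

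We claim that once the branches of type $k$ are restored, fewer than $\lceil m/b^k\rceil$ vertices of $X$ are uncovered.
Suppose $k$ is the first type for which this is false, so $a_k=\lceil m/b^k\rceil$.
At most $a_{k-1}$ branches of type $k$ succeeded.
Hence at least $\Delta a_k$ failed, and these have at least $a_k$ distinct tops.
By Lemma~\ref{lem:ext}, attach complete $b$-ary trees of depth $k$ to the images of $a_k$ such tops and to $a_k$ uncovered vertices of $X$.
This is allowed, as it adds at most $4a_kb^k\le2dm$ vertices and $\Delta+b\le d/2$.
Each of the two families of trees has at least $m$ vertices at depth $k$, so an edge of $H$ joins these two sets.

Keep the two root paths that lead to this edge, and delete the other vertices just added.
One of the paths starts at the image of the top of a failed branch.
Delete, in reverse order, all vertices added to $S^*$ since we began to treat that branch, still keeping the two paths.
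Every deletion removes a leaf, so by {\bf (E2)} the result is extendable.
Thus that branch could have succeeded, a contradiction.

For $k=\bar k$ the claim says that $X$ is covered.
Finally, add the omitted middle edges, using {\bf (E2)}.
\end{proof}

\subsection{Templates}

Let $\Lambda=10^4$.
A bipartite multigraph with sides of size $a$ is \defn{good} if it is a union of $k_0$ perfect matchings, and every subset $U$ of either side has at least $\min\{\Lambda|U|,(1-1/\Lambda)a\}$ neighbours.
The absolute constant $k_0$ is fixed by the following standard computation.

\begin{claim}\label{cl:good}
If $k_0$ is large enough, the union of $k_0$ independent uniformly random perfect matchings is good with probability $1-O(1/a)$.
\end{claim}

\begin{proof}
Choose $c>0$ such that $\min\{\Lambda z,1-1/\Lambda\}\le(z/e)^c$ for all $0<z\le1$, and take $k_0\ge(\Lambda+3)/c$.
A violating set of size $u$ has its neighbourhood inside a set of size $v=\lfloor\min\{\Lambda u,(1-1/\Lambda)a\}\rfloor$.
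There are at most $2(ea/u)^{(\Lambda+1)u}$ such pairs of sets, and each has probability at most $(v/a)^{k_0u}$.
The total is at most $2\sum_{u=1}^a(u/(ea))^{2u}=O(1/a)$.
\end{proof}

An \defn{$(R,t)$-template} is a bipartite multigraph with sides $X$ and $Y\cup R$, where $Y\cap R=\es$, which has a perfect matching between $X$ and $Y\cup R'$ for every $R'\subseteq R$ of size $t$.
Replacing every edge by a path of odd length gives another $(R,t)$-template, because such a path has a matching covering all its vertices and a matching covering exactly its interior.

\begin{claim}\label{cl:template}
Let $t\le|R|\le a/2$ with $a$ large, and let $X_1,X_2,Y,Y'$ be disjoint sets of size $a$ with $R\subseteq Y'$.
Place good multigraphs on $(X_1,Y)$, $(X_2,Y)$ and $(X_1,Y')$, and delete $Y'\sm R$ and all but $t$ vertices of $X_2$.
The result is an $(R,t)$-template with $|X|=a+t$, $|Y|=a$, at most $3k_0a$ edges and maximum degree at most $2k_0$.
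\end{claim}

\begin{proof}
Fix $R'$.
By Hall's theorem it suffices to check that $|\Gamma(U)|\ge|U|$ for subsets $U$ of $X$ and of $Y\cup R'$ with $|U|\le\lceil(a+t)/2\rceil\le0.8a$.
At least half of $U$ lies in one of the four sets.
So $U$ has at least $\min\{\Lambda|U|/2,(1-1/\Lambda)a\}\ge|U|$ neighbours in $Y$ or in $X_1$, respectively.
\end{proof}

\section{Properties of random graphs}\label{sec:random}

Set
\[
 p_-=\frac{\log n-\log\log n}{n},\qquad p_+=\frac{\log n+2\log\log n}{n},\qquad q=\frac{\log n}{1000n}.
\]
Take independent binomial random graphs $G^0,\dots,G^8$ on an $n$-set $V$, with $G^1,\dots,G^7\sim G(n,q)$, such that
\[
 G_-:=G^0\cup\dots\cup G^7\sim G(n,p_-),\qquad G_+:=G_-\cup G^8\sim G(n,p_+).
\]
The edge probability of $G^0$ is at least $0.99\log n/n$.
We couple the random graph process so that it passes through $G_-$ and $G_+$.

Fix a partition $V=\Va\cup\Vb\cup\Vc$ with $|\Va|=|\Vc|=n/100$.
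The absorbers will lie in $\Va$, the set $\Vb$ will provide expansion, and $\Vc$ will serve to join the vertices of degree $1$.
Let $\Small$ be the set of vertices with at most $\log n/20$ $G^0$-neighbours in $\Vb$, and let $Z=\Small\cup\Gamma_{G_+}(\Small)$.
Finally, put
\[
 \nu=\frac n{\log n},\qquad \theta=\lfloor(\log\log n)^{1/20}\rfloor,\qquad m_0=\theta^{21}\nu,\qquad m_1=\theta\nu,\qquad m_2=\frac\nu\theta.
\]

\begin{lemma}\label{lem:prop}
The following hold \whp{}.
\begin{description}
\item[(P1)] $G_-$ has an isolated vertex, is $m_0$-joined, and satisfies $|D_{\le1}(G_-)|\le\log^3n$. All degrees of $G_+$ lie between $2$ and $10\log n$.
\item[(P2)] $|Z|\le\sqrt n$. In $G_+$, the vertices of $\Small$ are at pairwise distance at least $5$, and every other vertex has at most one neighbour in $Z$.
\item[(P3)] Every set $U$ of at most $n/\sqrt{\log n}$ vertices spans at most $|U|\log^{2/3}n$ edges of $G_+$.
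\item[(P4)] Every vertex of $\Gamma_{G_+}(D_{\le1}(G_-))$ has at least $\Delta$ $G^0$-neighbours in $\Vc$.
\item[(P5)] $D_{\le1}(G_-)$ is $(1-\eps)\rho$-scattered in $G_+$.
\end{description}
\end{lemma}

We will use that a given vertex has at most one $G_-$-neighbour in a given set of $n-O(\log^4n)$ vertices with probability at most $\pi:=3\log^2n/n$.

\begin{proof}[Proof of (P1)]
Joinedness follows from Claim~\ref{cl:basic}, and the bound on $D_{\le1}(G_-)$ from Markov's inequality.
The other statements are classical; see~\cite{Bol}.
\end{proof}

\begin{proof}[Proof of (P2)]
Fix a set of at most five vertices.
The number of $G^0$-neighbours that one of them has in $\Vb$, outside this set, has mean at least $0.97\log n$.
By Chernoff's bound it is at most $\log n/20$ with probability at most $n^{-0.7}$.
These events are independent of each other and of the edges inside the set.
Thus \whp{} $|\Small|\le n^{0.4}$, and then $|Z|\le\sqrt n$ by {\bf (P1)}.
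In $G_+$, the expected number of paths of length at most $4$ between two vertices of $\Small$ is $O(n^{-0.4}\log^4n)$, and that of cycles of length at most $4$ meeting $\Small$ is $O(n^{-0.7}\log^4n)$.
A vertex outside $\Small$ with two neighbours in $Z$ would yield such a path or cycle.
\end{proof}

\begin{proof}[Proof of (P3)]
Put $y=\log^{2/3}n$.
For $u\le n/\sqrt{\log n}$ we have $eup_+/y\le(u/n)^{1/4}$, so the failure probability is at most
\[
 \sum_u\binom nu\left(\frac{eup_+}{y}\right)^{uy}\le\sum_u\left(e\left(\frac un\right)^{y/4-1}\right)^u=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of (P4)]
Given $u\ne v$, the vertex $u$ has fewer than $\Delta$ $G^0$-neighbours in $\Vc\sm\{v\}$ with probability $n^{-\Omega(1)}$.
So the expected number of offending edges $uv$ is at most $n^2p_+\pi\cdot n^{-\Omega(1)}=o(1)$.
\end{proof}

\begin{proof}[Proof of (P5)]
By {\bf (P1)} we need only exclude subtrees with $2\le j\le\log^3n$ vertices of $D_{\le1}(G_-)$ and $f<(j-1)(1-\eps)\rho$ edges.
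There are at most $4^f2^{f+1}$ unlabelled trees with $f$ edges and a marked set of vertices.
Each marked vertex must have at most one $G_-$-neighbour outside the tree.
Hence, for a given $j$, the expected number of such subtrees is at most
\[
 \sum_f2\cdot8^fn^{f+1}p_+^f\pi^j\le\sum_f2n(16\log n)^f\pi^j\le n^{-(\eps-o(1))(j-1)}.
\]
The sum over $j\ge2$ is $o(1)$.
\end{proof}

Now reveal $G^0$, and all edges of $G^1,\dots,G^8$ that meet $\Small$.
This determines $Z$, the set $D_{\le1}(G_-)\subseteq\Small$, and
\[
 \Vr:=(\Vc\sm Z)\cap\Gamma_{G^0}\bigl(\Gamma_{G_+}(D_{\le1}(G_-))\bigr).
\]
By Lemma~\ref{lem:prop}, \whp{} $|Z|\le\sqrt n$, $|\Vr|\le\log^6n$, and every vertex outside $\Small$ has at most one $G^0$-neighbour in $Z$.
For the rest of this section we condition on such an outcome.
On $V\sm Z$, the graphs $G^1,\dots,G^7$ are still independent with edge probability $q$.

\subsection{Scattered roots}

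\begin{lemma}\label{lem:roots}
The following holds \whp{}.
\begin{description}
\item[(P6)] Let $F$ be a forest with $|F|\le\log^6n$ and maximum degree at most $\Delta$, and let $K\subseteq V(F)$ be $(1+\eps/2)\rho$-scattered.
Then every injection $K\to\Vr$ extends to an embedding of $F$ in $G_-[\Vc\sm Z]$.
\end{description}
\end{lemma}

\begin{proof}
Put $h=30$, $y=\lceil\sqrt{\log n}\rceil$ and $M=y^h\ge\log^{15}n$.
In $G^1[\Vc\sm Z]$, greedily grow disjoint complete $(\Delta y)$-ary trees of depth $h$ from the vertices of $\Vr$.
Only $\log^{O(1)}n$ vertices need children, and each fails to find them with probability $n^{-\Omega(1)}$, so \whp{} we succeed.
Let $V'$ be the rest of $\Vc\sm Z$.
There are at most $\exp(\log^7n)$ choices of $F$, $K$ and the injection.
Fix one of them.

For $x\in K$ let $F_x$ be the ball of radius $h$ around $x$.
These balls are disjoint, and no edge joins two of them.
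There are $M$ embeddings of $F_x$ in the tree grown from the image of $x$, under which the set of vertices at depth $h$ has pairwise disjoint images.
Indeed, split the children of each vertex of that tree into $y$ blocks of size $\Delta$, and for $(i_1,\dots,i_h)\in[y]^h$ use only blocks number $i_s$ at depth $s$.

A \emph{candidate} $\phi$ consists of one of these $M$ embeddings for each $x\in K$, and an injection of the remaining vertices of $F$ into $V'$.
Let $E_\phi$ be the image of the set of edges not contained in a ball; we may assume that this set is nonempty.
We seek a candidate with $E_\phi\subseteq E(G^2)$.
In the notation of Theorem~\ref{thm:janson},
\begin{equation}\label{eq:janson}
 \frac\Sigma{\mu^2}\le\max_\phi\sum_{\es\ne J\subseteq E_\phi}q^{-|J|}\,\pr(J\subseteq E_\psi),
\end{equation}
where $\psi$ is a uniformly random candidate.

Fix $\phi$.
For a subtree $C$ of $E_\phi$ with $f\ge1$ edges and $i$ vertices outside $V'$, called its \emph{anchors}, put
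\[
 w(C)=\begin{cases}|F|\,\beta^fN^{-1}&\text{if }i=0,\\ \beta^fN^{i-1}&\text{if }i\ge1,\end{cases}
 \qquad\text{where }N=\frac n{200},\quad\beta=\frac{\Delta}{qN}=O\left(\frac1{\log n}\right).
\]
Suppose that the anchors of the components of $J$ come from $s$ different balls.
If $J\subseteq E_\psi$, then $\psi$ agrees with $\phi$ on these balls, which has probability $M^{-s}$.
A component with $f$ edges has at most $\Delta^f$ possible preimages under $\psi$ if it has an anchor, and at most $|F|\Delta^f$ otherwise.
Given the preimages, each vertex of $J$ in $V'$ contributes a factor of at most $1/N$ to the probability.
So the term of $J$ in \eqref{eq:janson} is at most $M^{-s}\prod_Cw(C)$, the product being over the components of $J$.

A given vertex lies in at most $\Delta^{2f}$ subtrees with $f$ edges.
Hence the subtrees without anchors have total weight $n^{-1+o(1)}$.
For each $x\in K$, the subtrees whose only anchor comes from $F_x$ have total weight at most $\Delta^h\sum_{f\ge1}(\Delta^2\beta)^f\le1$.

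Now let $C$ have $i\ge2$ anchors.
They come from distinct balls, since $F$ is acyclic.
As $K$ is scattered, $f+ih\ge(i-1)(1+\eps/2)\rho$, and so $f\ge(i-1)(1+\eps/3)\rho$.
Since $n=(\log n)^\rho$, this gives $N^{i-1}\le(\log n)^{f/(1+\eps/3)}$.
The total weight of these subtrees is therefore at most
\[
 |F|\sum_{f\ge\rho}\left(\Delta^2\beta(\log n)^{1/(1+\eps/3)}\right)^f=n^{-\Omega(1)}.
\]
Sum over all sets of subtrees, keeping the factor $1/M$ only for those balls that supply the anchor of a one-anchor subtree.
We obtain
\[
 \frac\Sigma{\mu^2}\le\exp\left(n^{-\Omega(1)}\right)\left(1+\frac eM\right)^{|K|}-1\le\log^{-8}n.
\]
By Theorem~\ref{thm:janson} our choice fails with probability at most $\exp(-\frac12\log^8n)$, and the union bound completes the proof.
\end{proof}

\subsection{A sequence of shrinking sets}

Reveal $G^1[\Va\sm Z]$, which is \whp{} $m_0$-joined.
Apply Lemma~\ref{lem:clean} to it, with $W$ being half of its vertex set.
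We get disjoint sets $V^\star,W^\star\subseteq\Va\sm Z$, each of size at least $n/300$, such that
\begin{equation}\label{eq:star}
 V^\star\cup W^\star\text{ $(\sqrt{\log n},m_0)$-expands into $W^\star$ in $G^1$.}
\end{equation}
We keep $W^\star$ for Section~\ref{sec:abs}.
Let $C_2=1000C_1d_0$.

\begin{lemma}\label{lem:sets}
By revealing $G^2,G^3,G^4$ we can \whp{} find disjoint sets $W_1,W_2,W_3\subseteq V^\star$ and a set $B$ with $Z\subseteq B\subseteq V\sm W_1$ for which the following hold in $G_-$.
\begin{description}
\item[(P7)] $|W_1|\sim\theta m_0$, $|W_2|\sim\theta m_1$, $C_2m_2\le|W_3|\le(C_2+1)m_2$ and $|B|\le2m_0$.
\item[(P8)] $V\sm B$ $(2d_0,m_0)$-expands into $W_1$. For $i=1,2$, the set $W_i\cup W_{i+1}$ induces an $(m_i/2)$-joined graph and $(2d_0,m_i)$-expands into $W_{i+1}$.
\item[(P9)] $V\sm\Small$ $(4d_0,m_0)$-expands into $\Vb\sm B$.
\end{description}
\end{lemma}

\begin{proof}
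We first find a set $U_2\subseteq V^\star$ of size $\theta m_1$ which induces an $(m_2/2)$-joined graph.
A typical set is too sparse for this, since $m_2q=o(1)$.

Put $h=\theta^4$, $a=\nu/\theta^2$ and $k=2h^2$, and split $V^\star$ into $h$ equal groups.
For $j=1,\dots,h$, let $A_j$ consist of $a$ vertices of the $j$th group which have at least $k$ $G^2$-neighbours in each of $A_1,\dots,A_{j-1}$.
In doing so we reveal only the numbers of such neighbours.
The vertices of the group qualify independently, each with probability at least
\[
 \left(\frac12\left(\frac{aq}{k}\right)^k\right)^h\ge\theta^{-11kh}=\exp\left(-22\theta^{12}\log\theta\right)\ge(\log n)^{-1/2}.
\]
By Chernoff's bound, \whp{} every group has enough qualifying vertices.

Given the revealed numbers, the neighbourhoods are independent and uniformly distributed.
So for $i<j$, given subsets of $A_i$ and $A_j$ of size at least $a/h$ have no edge between them with probability at most $(1-1/h)^{ka/h}\le e^{-2a}$.
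There are at most $h^24^a$ such pairs of subsets, so \whp{} each pair is joined by an edge.
Let $U_2=\bigcup_jA_j$.
A subset of $U_2$ of size $m_2/2>2a$ has at least $a/h$ vertices in each of two different parts.
It follows that $G^2[U_2]$ is $(m_2/2)$-joined.

Extend $U_2$ to a set $U_1\subseteq V^\star$ of size $\theta m_0$.
By Claim~\ref{cl:basic}, \whp{} $G^3[U_1]$ is $(m_1/2)$-joined and $G^4[V\sm Z]$ is $m_0$-joined.
Fix $W_3'\subseteq U_2$ of size $(C_2+1)m_2$, and apply Lemma~\ref{lem:clean} three times with $d=2d_0$:
\begin{itemize}
\item to $G^2[U_2]$, $m_2$ and $W_3'$, obtaining $B_3$;
\item to $G^3[U_1]$, $m_1$ and $W_2':=U_2\sm(W_3'\cup B_3)$, obtaining $B_2$;
\item to $G^4[V\sm Z]$, $m_0$ and $W_1':=U_1\sm(U_2\cup B_2)$, obtaining $B_1$.
\end{itemize}
Then $W_i=W_i'\sm B_i$ and $B=B_1\cup Z$ satisfy {\bf (P7)} and {\bf (P8)}.

In the last application, choose $B_1$ uniformly among the sets that satisfy the conclusion of Lemma~\ref{lem:clean}.
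The law of $G^4[V\sm Z]$ is invariant under permutations of $\Vb\sm Z$.
Hence, given its size, $B_1\cap\Vb$ is a uniformly random subset of $\Vb\sm Z$.
For $v\notin\Small$, fix $\log n/25$ of its $G^0$-neighbours in $\Vb\sm Z$.
The probability that $B_1$ contains at least half of them is at most $2^{\log n/25}(2m_0/n)^{\log n/50}=o(1/n)$.
So \whp{} every $v\notin\Small$ has at least $\log n/50$ neighbours in $\Vb\sm B$.
A set $U$ violating {\bf (P9)}, together with its neighbours in $\Vb\sm B$, would then span at least $|U|\log n/100$ edges on at most $(4d_0+1)|U|$ vertices, contrary to {\bf (P3)}.
\end{proof}

From now on we write
\[
 W=W_1\cup W_2\cup W_3,\qquad t_0=\lfloor|W_3|/2\rfloor.
\]

\subsection{Absorbers}\label{sec:abs}

An \defn{$(R,t)$-absorber} consists of a set $I$ disjoint from $R$, called its interior, and a list of \defn{wires} $(x_i,y_i,\ell_i)$.
The \defn{terminals} $x_i,y_i$ are distinct vertices outside $I\cup R$.
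We require that for every $R'\subseteq R$ of size $t$ there are disjoint $x_i$--$y_i$ paths of lengths $\ell_i$ whose interiors partition $I\cup R'$.

\begin{lemma}\label{lem:abs}
The graph $G_-[\Va\sm(Z\cup W_1\cup W_2)]$ \whp{} contains each of the following.
\begin{description}
\item[(P10)] A $(W_3,t_0)$-template with $O(m_2)$ vertices.
\item[(P11)] A $(W_3,t_0)$-absorber with $O(n/\log^2n)$ wires, each of length $O(\log n)$.
\end{description}
\end{lemma}

\begin{proof}
A \emph{link} between two disjoint sets of equal size is a good multigraph between them in which each edge is replaced by a path of length $25$.
Claim~\ref{cl:template} also produces templates from links, where deleting a vertex includes deleting the interiors of the paths at it.
We first describe the absorber as an abstract graph, and then find it in $G_-$.
All implicit constants in the description are absolute.

\medskip\noindent\emph{Routers.}
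Take $\Lambda$ disjoint parts of size $a=w\lambda\le n/\Lambda$, and join every two by a good multigraph.
Fix disjoint sets $\In,\Out$ of size $w$ in the first part.
A set of size $2a$ has more than $a/\Lambda$ vertices in each of two parts, so this graph is $2a$-joined.
A set $U$ of size at most $4a$ has at least $|U|/\Lambda$ vertices in some part, and thus at least $|U|/8$ neighbours in every other part.
So the edgeless graph on $\In\cup\Out$ is $(100,2a)$-extendable.
By Lemma~\ref{lem:ext}, every bijection $\In\to\Out$ is realised by disjoint paths of length $\lambda$.

A \emph{$w$-router} is the same construction with links in place of good multigraphs.
It realises every bijection $\In\to\Out$ by disjoint paths of length $25\lambda$.
Its number of vertices is determined by $w$, and is $\Theta(w\lambda)$.

\medskip\noindent\emph{Layers.}
Let $u\le|R|\le2k_0u$ and $w=400k_0^2u$.
Build two $(R,u)$-templates from links, with $a=4k_0u$, disjoint outside $R$.
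Denote their sides by $X^\pm$ and $Y^\pm\cup R$.
Attach a leaf to every vertex of $Y^-\cup Y^+$.
Let $\In$ consist of $X^-$ and the leaves at $Y^+$, and let $\Out$ consist of $X^+$ and the leaves at $Y^-$.

For any $R'\subseteq R$ of size $u$, the two perfect matchings and the pendant edges form disjoint paths of length $2$ from $\In$ to $\Out$.
They cover exactly the vertices outside $R\sm R'$.
Their number is $|Y^-|+|Y^+|+u\le2(a+36k_0a)+u\le w$.
We add separate paths of length $2$ so that $|\In|=|\Out|=w$, and call the result an \emph{$(R,u)$-layer}.

\medskip\noindent\emph{Stages.}
Let $t\le r=|R|$, where $n/\log^3n\le r\le|W_3|$, and let $j=C_3\lambda$ for a large integer constant $C_3$.
Take an $(R,t)$-template $J$ from Claim~\ref{cl:template}, with sides $X$ and $Y\cup R$, where $2r\le a\le2r+j$ and $j$ divides $a+t$.
The template $J$ is only used for bookkeeping: the vertices of $Y$ will belong to the absorber, but $X$ and the edges of $J$ will not.

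Split $X$ into $j$ groups of size $u=(a+t)/j$, and let $R_1,\dots,R_j$ be their neighbourhoods in $J$.
Then $u\le|R_i|\le2k_0u$, and no vertex lies in more than $2k_0$ of these sets.
For every $R'\subseteq R$ of size $t$, a perfect matching of $J$ partitions $Y\cup R'$ into sets $R_i'\subseteq R_i$ of size $u$.

A \emph{stage} consists of an $(R_i,u)$-layer with ends $\In_i,\Out_i$ for each $i\le j$, a $w$-router with ends $\In_{j+1},\Out_{j+1}$, and $w$ disjoint paths of length $25$ from $\Out_i$ to $\In_{i+1}$ for each $i\le j$.
These pieces are disjoint except as indicated.
Let $R^+$ be the set of vertices of the router outside $\In_{j+1}\cup\Out_{j+1}$, and let $t^+=|R^+|-w(25\lambda-1)$.
Since $|R^+|=\Theta(r\lambda/j)$, we can fix $C_3$ so that $|R^+|\le r/2$, and then $|R^+|=\Theta(r)$.
Pair $\In_1$ with $\Out_{j+1}$ arbitrarily, and declare each pair to be a wire of length $27j+25\lambda$.

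Given $R'$, let the $i$th layer cover $R_i'$.
This produces $w$ disjoint paths of length $27j$ from $\In_1$ to $\In_{j+1}$, and the router continues each of them to its prescribed terminal.
The paths avoid $R\sm R'$, and cover every other vertex of the stage except for exactly $t^+$ vertices of $R^+$.
Thus a stage, together with an $(R^+,t^+)$-absorber which meets it only in $R^+$, is an $(R,t)$-absorber.

Starting from $(W_3,t_0)$, we add stages until we reach a pair $(R,t)$ with $|R|<n/\log^3n$.
The sizes decrease geometrically, so the stages have $O(m_2)$ vertices and $O(m_2/\lambda)$ wires in total.

\medskip\noindent\emph{The last absorber.}
For this last pair, take again an auxiliary template $J$, with $a=2|R|$ and sides $X$ and $Y\cup R$.
For each edge $xv$ of $J$, with $x\in X$, form a gadget from two cycles
\[
 v\,a_1b_1a_2b_2\cdots a_\lambda b_\lambda\,v\qquad\text{and}\qquad z_1c_1z_2c_2\cdots z_\lambda c_\lambda\,z_1
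\]
and a $b_i$--$c_i$ path $P_i$ of length $\lambda$ for each $i$.
All its vertices other than $v$ are new.
When the gadget is \emph{off} we use the paths $a_iP_iz_i$.
When it is \emph{on} we use $a_1vP_\lambda z_1$ and the paths $a_iP_{i-1}z_i$ for $i\ge2$.
In both states $a_i$ is joined to $z_i$ for each $i$, and all new vertices are covered.
Switching the gadget on covers $v$ and lengthens the first path by one; the other lengths do not change.

For each $x\in X$, join the first paths of the at most $2k_0$ gadgets of $x$ in series, using new paths of length $\lambda$.
This forms one wire, whose prescribed length corresponds to exactly one of these gadgets being on.
Each pair $(a_i,z_i)$ with $i\ge2$ is a wire of length $\lambda+2$.
Switching on the gadgets of a perfect matching of $J$ shows that this is an $(R,t)$-absorber.
It has bounded degree, $O(n/\log n)$ vertices and $O(n/\log^2n)$ wires.
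It arises from the edgeless graph on $Y\cup R$ by the operations of Lemma~\ref{lem:ext}: each cycle is an edge closed by a long path, and the second cycle of a gadget is reached by growing $P_1$ leaf by leaf.

\medskip\noindent\emph{Finding links.}
We work in $G^1[V^\star\cup W^\star]$.
Let $S$ be the edgeless graph on $V^\star$ and the vertices of $W^\star$ used so far.
A \emph{growth step} is an application of Lemma~\ref{lem:ext} to $S$ which adds $o(n)$ vertices and has maximum degree $O(\log^{1/4}n)$.
By {\bf (E1)}, a growth step at worst halves the factor of expansion into the unused part of $W^\star$.
So \eqref{eq:star} permits any bounded number of growth steps.

Suppose we are given pairs $(A_i,A_i')$ of disjoint subsets of $V(S)$, with each vertex in $O(1)$ pairs, and with
\begin{equation}\label{eq:pairs}
 |A_i|=|A_i'|=s_i\ge\frac n{\log^5n},\qquad\sum_i\sqrt{s_i}=o(\sqrt n).
\end{equation}
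We claim that one growth step and one unrevealed graph of edge probability $q$ \whp{} give a link for every pair, all with new and disjoint interiors.

Put $\gamma_i=\lceil100\sqrt{n/s_i}\rceil\le\log^3n$.
To each vertex of $A_i\cup A_i'$ attach $k_0$ trees with degrees $O(\log^{1/4}n)$, each having $\gamma_i$ leaves, all at depth $12$.
This adds $O(\sum_is_i\gamma_i)=o(n)$ vertices, so it is a growth step.
Now reveal the new graph.
For each $i$ and each $k\le k_0$, form an auxiliary bipartite graph in which $x\in A_i$ and $y\in A_i'$ are adjacent if a new edge joins a leaf of the $k$th tree of $x$ to a leaf of the $k$th tree of $y$.
These are independent binomial random bipartite graphs, with edge probability $1-(1-q)^{\gamma_i^2}\ge5\log n/s_i$.
By Claim~\ref{cl:basic}, each has a perfect matching with probability $1-O(1/s_i)$.
A uniformly chosen one is, by symmetry, a uniformly random bijection.
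By Claim~\ref{cl:good}, the union of the $k_0$ chosen matchings is good with probability $1-O(1/s_i)$, and its edges correspond to internally disjoint paths of length $25$.
There are at most $\log^3n$ pairs by \eqref{eq:pairs}, so the claim follows.

\medskip\noindent\emph{Assembly.}
The numbers $r,t,u,w$ of every stage are determined by $|W_3|$.
Whenever we need vertices that are not supplied by a growth step, we take them from $V^\star\sm W$; only $o(n)$ are needed.
We proceed in the following order.
\begin{enumerate}
\item Using $G^5$, build the routers of all stages. This fixes all the sets $R$, so we can choose the sets $Y$ and $R_i$.
\item Using $G^6$, build the templates of all layers. Also build a $(W_3,t_0)$-template with $a=2|W_3|$, which gives {\bf (P10)}.
\item In one growth step, add the leaves and the separate paths of the layers, and the last absorber.
\item Using $G^7$, build a link for each pair $(\Out_i,\In_{i+1})$, and keep the paths of one of its perfect matchings.
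\end{enumerate}
It remains to check the hypotheses of the claim.
Each vertex lies in $O(1)$ pairs.
A stage with $|R|=r$ requires $O(1)$ pairs of size $\Theta(r)$ and $O(\lambda)$ pairs of size $\Theta(r/\lambda)$.
All sizes are therefore $\Omega(n/\log^4n)$, and the stage contributes $O(\sqrt{r\lambda})$ to the sum in \eqref{eq:pairs}.
The total is $O(\sqrt{m_2\lambda})=O(\sqrt{n/\theta})=o(\sqrt n)$, as required.
\end{proof}

\section{Embedding the trees}\label{sec:embed}

This section is deterministic.
We assume {\bf (P1)}--{\bf (P11)}, and let $G$ be any graph without isolated vertices such that $G_-\subseteq G\subseteq G_+$.
Fix an integer $L=O(\log n)$ which is at least $10\lambda$ and exceeds the length of every wire in {\bf (P11)} by at least $2\lambda$.
We will prove the following two lemmas.

\begin{lemma}\label{lem:many}
$G$ contains every $T\in\cT(n,\Delta)$ with at least $\nu/\sqrt\theta$ leaves.
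\end{lemma}

\begin{lemma}\label{lem:few}
Let $T$ be a connected $n$-vertex graph of maximum degree at most $\Delta$.
Suppose that $T$ has at least $n/(2L)$ disjoint bare paths of length $L$, and that deleting their interiors leaves a forest $T_0$.
If some set $K\subseteq D_1(T)$ of size $n_1(G)$ is $(1+\eps)\rho$-scattered in $T_0$, then $G$ contains $T$.
\end{lemma}

In both proofs we first attach an absorbing structure to a part of $T$.
The next lemma then embeds the rest, leaving uncovered only vertices of $W_3$.

\begin{lemma}\label{lem:funnel}
Let $A\subseteq V\sm W$, and let $T'$ be a graph on $|A|+|W|-t_0$ vertices with maximum degree at most $\Delta$.
Suppose that $T'$ is obtained from a subgraph $T''$, with $|T'|-|T''|\ge n/4$, by
\begin{description}
\item[(a)] attaching a tree at one vertex, or
\item[(b)] adding disjoint paths of length $L$, each with exactly its two ends in $T''$.
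\end{description}
Suppose that $T''$ is embedded in $G[A]$, and that the unused vertices of $A$ are partitioned as $X_0\cup W_0$, where $|X_0|\le2m_0$, $W_0\cap B=\es$, and $A$ $(2d_0,m_0)$-expands into $W_0$.
Then the embedding extends to an embedding of $T'$ in $G[A\cup W]$ whose $t_0$ unused vertices all lie in $W_3$.
\end{lemma}

\begin{proof}
At any moment, let $\partial$ be the set of images of the embedded vertices that have an unembedded neighbour.
In case {\bf (b)} we order the paths arbitrarily, and ``the next vertices'' always means what remains of the next few whole paths.
In case {\bf (a)} it means the first unembedded vertices in a depth-first order which always visits a largest branch last.
An initial segment of this order has $O(\log n)$ vertices with a child outside it.
Indeed, apart from its last vertex, these are ancestors of the last vertex at which the search entered a branch of at most half the size.

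There are four rounds, $i=0,1,2,3$.
Put $m_{-1}=m_0$.
At the start of round $i$ the following will hold.
\begin{itemize}
\item The unused vertices are those of $W_i\cup\dots\cup W_3$ and of a set $X_i$ with $|X_i|\le21d_0m_{i-1}$.
\item The graph $H_i=G[W_i\cup X_i\cup\partial]$ is $m_{i-1}$-joined, and its vertex set $(2d_0,m_{i-1})$-expands into $W_i$.
\end{itemize}
This is true for $i=0$.
We have $|W_0|\ge n/5$, so by {\bf (P7)} $|W_i|\ge C_2m_{i-1}$ for every $i$.
There are always exactly $t_0$ more unused vertices than unembedded ones, so we do not run out of vertices to embed before round $3$.
Each round $i\le2$ has three steps.
\begin{enumerate}
\item Embed the next $(1/2+o(1))|W_i|$ vertices in $W_i\cup X_i$, covering $X_i$.
\item Embed the next vertices in $W_i$, until $(20+o(1))d_0m_i$ vertices of $W_i$ are unused.
\item Embed in $W_i$ all vertices which, at the end of Step 2, are unembedded and have an embedded neighbour.
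\end{enumerate}
Round $3$ consists of Step 1 alone, applied to all the remaining vertices.
Their number is $|X_3|+|W_3|-t_0$, which lies between $|W_3|/2$ and $2|W_3|/3$.

We first bound $\partial$.
In case {\bf (a)}, the embedded vertices form an initial segment together with the vertices added in at most three executions of Step 3.
So $|\partial|=O(\log n)$ throughout.
In case {\bf (b)}, the unfinished paths always have length at least $L-6$.
From the end of Step 2 of round $0$ there are $O(|W_1|/L)=o(m_2)$ of them.
From then on, in both cases, $|\partial|=o(m_2)$ and Step 3 embeds $o(m_2)$ vertices.

For Step 1, the edgeless graph on $X_i\cup\partial$ is $(2d_0,m_{i-1})$-extendable in $H_i$ by {\bf (E1)}.
In case {\bf (b)}, temporarily omit the last $\lambda$ edges of each selected path, making it pendant.
Let $Q$ be the set of vertices now to be embedded that have depth at least $\frac12\log_\Delta n$.
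In case {\bf (a)} this excludes $O(\sqrt n\log n)$ vertices, and in case {\bf (b)} it includes at least half of each path.
Hence
\[
 |Q|\ge|W_i|/5\ge42C_1d_0m_{i-1}.
\]
At most $2|W_i|/3\le|W_i|-24d_0m_{i-1}$ vertices are to be embedded, so Lemma~\ref{lem:cover} applies and covers $X_i$.
In case {\bf (b)} we then complete the selected paths by Lemma~\ref{lem:ext}.

Let $W'$ be the unused part of $W_i$.
By {\bf (E1)}, $V(H_i)$ $(d_0,m_{i-1})$-expands into $W'$.
So the edgeless graph on the current set $\partial$ is $(d_0,m_i)$-extendable in $G[W'\cup\partial]$.
This graph is $m_i$-joined: by {\bf (P1)} if $i=0$, and by {\bf (P8)} and $|\partial|\le m_i/2$ if $i=1,2$.
Thus Lemma~\ref{lem:ext} performs Steps 2 and 3.

Let $X_{i+1}$ be the unused part of $W_i$.
Step 3 ensures that $\partial\subseteq W_i$, so the conditions for the next round follow from {\bf (P1)} and {\bf (P8)}.
After round $3$, only vertices of $W_3$ are unused.
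\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Choose a $G$-neighbour of each vertex of $\Small$.
By {\bf (P2)} these neighbours are distinct and lie in $Z\sm\Small$.
Adding the corresponding edges to the template of {\bf (P10)}, we get a $(W_3,t_0)$-template in $G$ with sides $P$ and $Y\cup W_3$, where $\Small\subseteq Y$ and $|P|=|Y|+t_0=O(m_2)$.
Let $A=V\sm(Y\cup W)$.

By grouping the branches at a centroid $o$, split $T$ into subtrees $T_1,T_2$ which share only $o$ and have at least $n/3$ vertices each.
We may assume that $T_1$ contains at least half of the leaves of $T$.
Let $Q$ be the set of vertices of $T_1$ which are adjacent to a leaf and lie at distance at least $\frac12\log_\Delta n$ from $o$.
Reserve one leaf at each vertex of $Q$.
We have
\[
 |Q|=\Omega(\nu\theta^{-1/2}),\qquad|P|+|P|^{0.99}m_0^{0.01}=O(\nu\theta^{-0.78}).
\]

Map $o$ to a vertex $v\in\Vc\sm B$, and let $X_0=(A\cap B)\sm P$.
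The set $\Vb\sm B$ lies in $A$ and avoids $\{v\}\cup P\cup X_0$.
So by {\bf (P9)} the edgeless graph on $\{v\}\cup P\cup X_0$ is $(4d_0,m_0)$-extendable in $G[A]$.
By Lemma~\ref{lem:cover}, embed $T_1$ without its reserved leaves so that the image of $Q$ contains $P$.
By Lemma~\ref{lem:ext}, add those reserved leaves whose neighbours were not mapped to $P$.

Let $T'$ be $T$ without the other $|P|$ reserved leaves.
Then $|T'|=|A|+|W|-t_0$, and by {\bf (E1)} case {\bf (a)} of Lemma~\ref{lem:funnel} applies, with $T_2$ as the attached tree.
It embeds $T'$, leaving uncovered only $Y$ and a set $R'\subseteq W_3$ of size $t_0$.
A perfect matching between $P$ and $Y\cup R'$ supplies the missing leaves.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
We have $D_1(G)\subseteq D_{\le1}(G_-)\subseteq\Small$, and so $|K|\le\log^3n$.
For each $v\in\Small\sm D_1(G)$ choose two $G$-neighbours $x,y$, and add the path $xvy$ to the absorber of {\bf (P11)} as a wire of length $2$.
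By {\bf (P2)} these paths are disjoint, and they avoid $D_1(G)$ and its neighbours.
We obtain a $(W_3,t_0)$-absorber with $o(n/L)$ wires.
Let $I$ be its interior, so $|I|=o(n)$, and let
\[
 A=V\sm(I\cup W\cup D_1(G)).
\]

We first cover $D_1(G)$.
Start with the subforest of $T_0$ formed by the edges at $K$.
While two of its components are within distance $2\lambda$ in $T_0$, add a shortest path between two components.
The resulting forest $F$ has $O(\log^4n)$ vertices.
Let $F'=F-K-\Gamma_T(K)$, and let $K'$ be the set of vertices of $F'$ with a neighbour in $\Gamma_T(K)$.
If a subtree of $F'$ contains $j\ge2$ vertices of $K'$, then by acyclicity they correspond to $j$ distinct vertices of $K$.
So the subtree has at least $(j-1)(1+\eps)\rho-2j$ edges, and $K'$ is $(1+\eps/2)\rho$-scattered in $F'$.

Map $K$ bijectively to $D_1(G)$, and the neighbour of each vertex of $K$ to the neighbour of its image.
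By {\bf (P2)} and {\bf (P4)}, we can map $K'$ injectively into $\Vr$, preserving the edges to $\Gamma_T(K)$.
By {\bf (P6)} this extends to an embedding of $F$, with $F'$ inside $\Vc\sm Z$.
Next, add to $F$ one vertex from each component of $T_0$ that misses $K$.
As $T$ is connected, there are $O(n/L)$ such components, and we map these vertices to unused vertices of $\Vc\sm Z$.

We check that $T_0$ arises from $F$ by the operations of Lemma~\ref{lem:ext}.
Root each component of $T_0$ at a vertex of $F$, and list the components of $F$ inside it by increasing depth of their top vertices.
Join each of them, after the first, to the subtree built so far, by the upward path from its top $v$.
The interior of this path avoids $F$, because every component containing a proper ancestor of $v$ was listed earlier.
Let $u$ be the other end of the path.
If $u\in V(F)$, the path has length more than $2\lambda$.
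Otherwise $u$ is an ancestor of an earlier top $v'$, which is no deeper than $v$, and so
\[
 2\operatorname{dist}(u,v)\ge\operatorname{dist}(v,v')>2\lambda.
\]
After these long paths, the rest of $T_0$ is obtained by attaching leaves.
None of these operations involves a vertex of $K$.

Assign a different bare path to each wire $(x_i,y_i,\ell_i)$.
Map its vertices at distance $\lambda$ and $\lambda+\ell_i$ from one end to $x_i$ and $y_i$, and reserve the segment between them.
The two outer segments have length at least $\lambda$.
Let $T'$ be $T$ without $K$ and the interiors of the reserved segments.
Since $\sum_i(\ell_i-1)=|I|+t_0$, we have $|T'|=|A|+|W|-t_0$.
Let $T''$ be the union of $T_0-K$ and the outer segments.
Then $T'$ is obtained from $T''$ by adding the unassigned bare paths, which have at least $n/4$ interior vertices.

Let $S$ consist of the image of $F-K$, the terminals, and the set $X_0$ of all other vertices of $A\cap B$.
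The set $A$ avoids $\Small$ and contains $\Vb\sm B$, while $S$ avoids $\Vb\sm B$.
So by {\bf (P9)}, $S$ is $(4d_0,m_0)$-extendable in $G[A]$.
Lemma~\ref{lem:ext} extends our map to an embedding of $T''$ which avoids $X_0$.
By {\bf (E1)}, case {\bf (b)} of Lemma~\ref{lem:funnel} extends it further to $T'$.
The uncovered vertices are now those of $I$ and $t_0$ vertices of $W_3$.
The absorber covers them by paths with the ends and the lengths of the reserved segments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:random}, {\bf (P1)}--{\bf (P11)} hold \whp{}.
By {\bf (P1)}, every graph of the process without isolated vertices contains $G_-$.
Since $G_+$ has minimum degree at least $2$, the statement for $G_+$ implies the statement for all later graphs.
So let $G_-\subseteq G\subseteq G_+$.

For {\bf (i)}, by Lemma~\ref{lem:many} we may assume that $T$ has $\ell<\nu/\sqrt\theta=o(n/L)$ leaves.
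By a lemma of Krivelevich~\cite{Kri10}, an $n$-vertex tree with $\ell$ leaves has at least $n/(L+1)-2\ell$ disjoint bare paths of length $L$.
Subsets of scattered sets are scattered, so Lemma~\ref{lem:few} applies.

For {\bf (ii)}, the vertices of $D_1(G)\subseteq D_{\le1}(G_-)$ are leaves of any spanning tree of $G$, and by {\bf (P5)} they are $(1-\eps)\rho$-scattered in it.

Finally, $G(n,p)$ is distributed as the process at an independent random time, and \whp{} it has no isolated vertices if $np-\log n\to\infty$.
\end{proof}

We can now also justify the statement about the KeyChain.
All but $O(\log^2n)$ of its vertices lie on one bare path, which we cut into disjoint paths of length $L$.
Deleting their interiors leaves a forest in which the pendant vertices of the KeyChain are $(3\rho/2)$-scattered.
So Lemma~\ref{lem:few}, with $\eps=1/2$, applies whenever $n_1(G)\le\lfloor\log n\rfloor$, a condition which is clearly necessary.
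If $np-\log n\to\infty$, it holds \whp{} in $G(n,p)$, because the expectation of $n_1$ is $o(\log n)$.

\section{The number of leaves}\label{sec:leaves}

\begin{proof}[Proof of Proposition~\ref{prop:leaves}]
Let $G$ be the first connected graph of the process.
By {\bf (P1)}, \whp{} $n_1(G)\le\log^3n$.
For $np=\log n+\frac12\log\log n$, the graph $G(n,p)$ is \whp{} connected and has $(1+o(1))\sqrt{\log n}$ vertices of degree $1$ (see~\cite{Bol}).
Hence \whp{} $n_1(G)\ge\frac12\sqrt{\log n}$.
We apply Theorem~\ref{thm:main} with $\eps/2$.

Let $T\in\cT(n,\Delta)$ have $\ell\ge(\Delta-1)^{(1+\eps)\rho}$ leaves.
Root it at a leaf, and put $r=\lceil(1+\eps/2)\rho\rceil$.
As long as a leaf of $T$ of depth at least $r$ remains, select a deepest one, and remove the branch containing it at its ancestor at distance $r$.
Each step removes at most $(\Delta-1)^r$ leaves of $T$, and at most $(\Delta-1)^r$ are left at the end.
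So we select at least $\ell/(\Delta-1)^r-1\ge\log^3n$ leaves.
Their upward paths of length $r$ are edge-disjoint.
A subtree with $j$ selected leaves contains the paths of all of them, except possibly that of the one selected last.
The selected leaves are therefore $r$-scattered, and $G$ contains $T$.

For the second statement, take the complete $(\Delta-1)$-ary tree of depth $h=\lceil(1-\eps)\rho\rceil$, and attach a path at its root to obtain a tree $T\in\cT(n,\Delta)$.
Any $j$ of its $(\Delta-1)^h$ leaves at depth $h$ lie in a subtree with at most $jh$ edges.
If they are $(1-\eps/2)\rho$-scattered, then $jh\ge(j-1)(1-\eps/2)\rho$, which forces $j\le3/\eps$.
Thus $\kappa_{(1-\eps/2)\rho}(T)\le3/\eps+1<n_1(G)$, and $G$ does not contain $T$.
\end{proof}

\end{document}
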